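\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Explicit bounds for the small points of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree $d\geq 2$ over a number field $K$ with $s$ bad places, the archimedean ones included. We prove that $f$ has at most $2\cdot 10^{11}\,ds\log(ds)/\log d$ preperiodic points in $\PP^1(K)$, and that the same bound holds for points of small canonical height. The only previous bound of order $s\log s$ for general rational maps was ineffective, and the one for polynomials was quadratic in $d$. The result also holds over function fields, where the factor $ds$ is optimal. We deduce an effective lower bound for non-zero canonical heights.
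\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field or the function field of a smooth projective curve over any field. In the first case, let $|\cdot|_v$ extend one of the usual absolute values of $\Q$ and put $n_v=[K_v:\Q_v]/[K:\Q]$. In the second, put $|a|_v=e^{-\mathrm{ord}_v a}$ and $n_v=\deg v$. Then $\sum_v n_v\log|a|_v=0$ for $a\in K^\times$. Write $\C_v$ for the completion of an algebraic closure of $K_v$, and set $\ep_v=1$ if $v$ is archimedean and $\ep_v=0$ otherwise.

To a rational map $f\in K(z)$ of degree $d\geq 2$ is attached the canonical height \cite{CS}
\[
\hh_f(x):=\lim_{j\to\infty}d^{-j}h(f^j(x)),\qquad\text{where}\quad h([x_0:x_1]):=\sum_v n_v\log\max\{|x_0|_v,|x_1|_v\}.
\]
It vanishes at the preperiodic points of $f$, that is, the points with finite forward orbit. We call a place \emph{bad} if it is archimedean or if $f$ does not have potentially good reduction there, and we let $s$ be the number of bad places. \emph{Over a function field, we always assume that $f$ is not isotrivial.}

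For number fields, Morton and Silverman \cite{MS} conjectured that the number of preperiodic points in $\PP^1(K)$ is bounded in terms of $d$ and $[K:\Q]$. Silverman \cite[Conjecture 4.98]{Sil07} conjectured that the non-zero values of $\hh_f$ on $\PP^1(K)$ are at least a constant multiple of a suitable height of $f$. Both conjectures are open, although Zhang \cite{Zhang} has recently bounded the number of preperiodic points of $z^d+c$ over a fixed number field when $d\geq4$. For general maps, the known unconditional bounds involve $s$.

Even with $s$ allowed, the correct size of such a bound has not been known. Unit equations give effective results which are exponential in $s$; see \cite{Tro,CTV}. Benedetto \cite{Ben} obtained the order $s\log s$ for polynomials, and Yap \cite{Yap} extended this to all rational maps and to points of small height. Yap's proof passes to a limit along an ultrafilter, so its constants are ineffective and their dependence on $d$ is unspecified. Our purpose is to give an effective bound which is close to optimal in $d$ and $s$ simultaneously.

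To state it, we measure the size of $f$ by its minimal resultants, as in \cite{Yap}. A \emph{lift} of $f$ is a pair $F=(P,Q)$ of binary forms of degree $d$ with $f=[P:Q]$. Let $|F|_v$ be the largest absolute value of a coefficient of $P$ or $Q$, and define
\begin{equation}\label{def:rho}
\rho_v(f):=\ep_v+\inf_F\frac{1}{2d^2}\log^+\frac{|F|_v^{2d}}{|\Res F|_v},
\qquad H(f):=\sum_v n_v\rho_v(f),
\end{equation}
where $F$ runs over the lifts of all $\mathrm{PGL}_2(\C_v)$-conjugates of $f$. Only bad places contribute to $H(f)$. We always have $H(f)>0$, and $H(f)\geq1$ over a number field. Moreover, $H(f)$ dominates a multiple of the height of $f$ in moduli space; see Lemma \ref{Moduli}.

\begin{thm}\label{Main}
Let $f\in K(z)$ have degree $d\geq2$ and $s$ bad places. Then
\[
\#\Big\{x\in\PP^1(K):\ \hh_f(x)\leq\frac{H(f)}{1000\,s}\Big\}\leq 2\cdot10^{11}\cdot ds\,\frac{\log(ds)}{\log d}.
\]
\end{thm}

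\begin{cor}\label{PrePer}
The map $f$ has at most $2\cdot10^{11}\,ds\log(ds)/\log d$ preperiodic points in $\PP^1(K)$.
\end{cor}

\begin{rem*}
If $L/K$ is an extension of number fields of degree $D$, then $H(f)$ is the same over $L$ and there are at most $Ds$ bad places. Thus Theorem \ref{Main} also makes explicit the theorem of Baker \cite{Bak06} that $\PP^1(L)$ has $O_f(D\log 2D)$ points of height at most $c(f)/D$.
\end{rem*}

For comparison, the earlier bounds for the number of preperiodic points over a number field have the shape
\[
\begin{cases}
\dfrac{d^2-2d+2}{\log d}\,s\log s & \text{asymptotically for large $s$, if $f$ is a polynomial \cite{Ben},}\\[3mm]
e^{O(s)}\,d^2 & \text{for all $f$ \cite{CTV},}\\[1mm]
e^{O(s)}\,d & \text{if $f$ has a rational cycle of length at least $2$ \cite{CTV},}\\[1mm]
c(d)\,s\log 2s & \text{for all $f$, with $c(d)$ ineffective \cite{Yap}.}
\end{cases}
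\]
In \cite{CTV}, $s$ counts all places of bad reduction of the given model. Apart from the size of the absolute constant, Corollary \ref{PrePer} improves on each of these bounds, and it saves a factor $d$ even for polynomials.

Little more can be true in this generality. In Section \ref{sec:Examples} we recall maps over global function fields with more than $(d-1)s$ rational preperiodic points, where $d$ is any prime power and $s=(d^k-1)/(d-1)$ for any $k\geq 1$. For these maps, Corollary \ref{PrePer} is sharp up to a factor $O(k)$. The factor $\log(ds)/\log d$ cannot be replaced by a constant, but we do not determine its true order. Nor do we remove the dependence on $s$, as the conjecture of Morton and Silverman would require.

Theorem \ref{Main} also yields a lower bound for heights.

\begin{cor}\label{Lang}
If $x\in\PP^1(K)$ is not preperiodic, then
\[
\hh_f(x)\geq (ds)^{-10^{12}ds}\,H(f).
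\]
\end{cor}

This is an effective form of Silverman's conjecture for maps with a bounded number of bad places. Bounds of this type were proved by Looper \cite{Loo} for polynomials and, ineffectively, by Yap \cite{Yap} for rational maps. The exponent must grow at least linearly in $d$, already for $K=\Q$ and $s=1$.

The saving in the $d$-aspect rests on the following inequality for the dynamical Green's function $g_v$ of $f$, whose definition is recalled in Section \ref{sec:Prelim}.

\begin{thm}\label{Green}
For every place $v$ and any $N\geq2$ distinct points $x_1,\dots,x_N\in\PP^1(\C_v)$,
\[
\frac{1}{N(N-1)}\sum_{i\neq j}g_v(x_i,x_j)\geq-50\,\rho_v(f)\cdot\frac dN\cdot\frac{\log(dN)}{\log d}.
\]
\end{thm}

A lower bound of order $-(\log N)/N$ is due to Baker \cite{Bak06}, generalizing inequalities of Mahler and Elkies. His constant involves the radius of the homogeneous filled Julia set, and bounding this radius by the resultant leads to $d^2$ in place of $d$. The factor $d$ in Theorem \ref{Green} is best possible.

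The global strategy goes back to Hindry and Silverman \cite{HS} and underlies \cite{Bak06,Ben,Yap}. The Green's functions at all places sum to a height, and each of them is almost non-negative on average. One may therefore discard every place except the worst one, at a small cost. Our proof of Theorem \ref{Green} follows Baker in building a basis of forms out of the iterates of $F$. The new ingredient there is Lemma \ref{Sylvester}, which shows that up to $d$ points together lose only one factor of the resultant. At the worst place, Proposition \ref{Repulsion} replaces the degeneration argument of \cite{Yap} with a comparison between a set of small points and a random set of its preimages. We have not tried to optimize the numerical constants.

The paper is arranged as follows. Section \ref{sec:Prelim} collects standard facts on Green's functions and resultants. In Section \ref{sec:Separation}, we choose a coordinate adapted to a given finite set. Sections \ref{sec:Explicit} and \ref{sec:Repulsion} contain the two local estimates on which everything depends. Section \ref{sec:Examples} gives the examples mentioned above, and Section \ref{sec:Count} assembles the global argument. In particular:
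\begin{itemize}
\item Theorem \ref{Main} and Corollaries \ref{PrePer} and \ref{Lang} are proved in Section \ref{sec:Count}.
\item Theorem \ref{Green} is proved in Section \ref{sec:Explicit}.
\end{itemize}

\section{Preliminaries}\label{sec:Prelim}

Until Section \ref{sec:Examples}, we mostly work at one place $v$ and omit it from the notation. Thus $k=\C_v$, $\ep=\ep_v$ and $\rho=\rho_v(f)$. We abbreviate
\[
\ell(t):=\frac{\log(dt)}{\log d}\qquad\text{for } t\geq1.
\]

\subsection{Green's Functions}
A general reference for this subsection is \cite[Chapter 10]{BR}. Give $k^2$ the Euclidean norm if $\ep=1$ and the maximum norm if $\ep=0$, and put $x\wedge y=x_0y_1-x_1y_0$. A point of $\PP^1(k)$ will be represented by a unit vector, denoted by the same letter, unless we say otherwise. Then $|x\wedge y|\leq1$ is the chordal metric, which is an ultrametric if $\ep=0$. Set
\[
\delta(x,y):=-\log|x\wedge y|\geq0.
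\]

For a lift $F$ of $f$, the function $\log\|F(z)\|-d\log\|z\|$ is bounded on $k^2\setminus\{0\}$. Hence the limit $G(z):=\lim_j d^{-j}\log\|F^j(z)\|$ exists, and it satisfies
\begin{equation}\label{G-rules}
G(\lambda z)=G(z)+\log|\lambda|,\qquad G(F(z))=d\,G(z).
\end{equation}
The \emph{Green's function} of $f$ is defined for $x\neq y$ by
\begin{equation}\label{def:g}
g(x,y):=-\log|x\wedge y|+G(x)+G(y)-\frac{\log|\Res F|}{d(d-1)}.
\end{equation}
This expression is unchanged when $x$, $y$ or $F$ is rescaled. If $\gamma\in\mathrm{SL}_2(k)$, then $\gamma^{-1}F\gamma$ has the same resultant as $F$, and the function attached to it is $G\circ\gamma$. So $g$ does not depend on the choice of coordinate on $\PP^1$. Taking $x$, $y$ and $F$ with coefficients in $K$ and applying the product formula, we obtain
\begin{equation}\label{Global}
\sum_v n_v\,g_v(x,y)=\hh_f(x)+\hh_f(y)\qquad\text{for distinct } x,y\in\PP^1(K).
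\end{equation}

We call $F$ \emph{normalized} if $\Res F=1$. Since $k$ is algebraically closed, any lift can be normalized by scaling. For a normalized lift, put
\[
\rho_F:=\ep+\frac1d\log^+|F|.
\]
By \eqref{def:rho}, $\rho$ is the infimum of $\rho_F$ over the normalized lifts of the conjugates of $f$.

\begin{lem}\label{Pullback}
Let $z_1,\dots,z_d$ be the preimages of $y\in\PP^1(k)$ under $f$, listed with multiplicity. If $f(x)\neq y$, then
\[
\sum_{i=1}^d g(x,z_i)=g(f(x),y).
\]
\end{lem}

\begin{proof}
Let $F$ be normalized. Represent the $z_i$ by vectors, not necessarily of norm one, such that $F(Z)\wedge y=\prod_i(Z\wedge z_i)$ identically in $Z$. By \eqref{G-rules} and \eqref{def:g}, it is enough to prove that $\sum_iG(z_i)=G(y)$. Write $F(z_i)=\lambda_iy$ and choose a vector $y'$ with $y\wedge y'=1$. Then
\[
\prod_i\lambda_i=\prod_i\big(F(z_i)\wedge y'\big)=\pm\Res(F\wedge y,F\wedge y')=\pm\Res F=\pm1.
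\]
Now sum the identities $d\,G(z_i)=\log|\lambda_i|+G(y)$ over $i$.
\end{proof}

\subsection{Elementary Estimates}
Let $V_m$ be the $m$-dimensional space of binary forms of degree $m-1$. All determinants are taken with respect to monomial bases. For vectors $z_1,\dots,z_m\in k^2$, put
\[
\Delta(z_1,\dots,z_m):=\prod_{i<j}|z_i\wedge z_j|.
\]
If $\cB=(p_1,\dots,p_m)$ is a basis of $V_m$, then Vandermonde's formula gives
\begin{equation}\label{Vandermonde}
|\det(p_i(z_j))|=|\det\cB|\cdot\Delta(z_1,\dots,z_m).
\end{equation}
The next lemma is a form of the determinant identity used in \cite{Bak06}.

\begin{lem}\label{Tensor}
For $m\geq1$, the linear map $V_m\otimes V_d\to V_{md}$ given by $p\otimes q\mapsto p(P,Q)\,q$ has determinant $\pm(\Res F)^{m(m-1)/2}$.
\end{lem}

\begin{proof}
The determinant is an integer polynomial in the coefficients of $P$ and $Q$, homogeneous of degree $md(m-1)$, so we may work over $\C$. Suppose that $\Res F\neq0$ and that $\sum_iP^iQ^{m-1-i}q_i=0$ with $q_i\in V_d$ not all zero. Since $P$ and $Q$ are coprime, $P$ divides the first non-zero $q_i$. This is impossible, as $\deg q_i<d$.

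Hence the determinant vanishes only where the irreducible polynomial $\Res F$ does, and so it equals $c(\Res F)^e$. Comparing degrees gives $e=m(m-1)/2$. For $F=(X^d,Y^d)$ the map takes one monomial basis to the other, so $c=\pm1$.
\end{proof}

The moduli space of rational maps of degree $d$ is an affine scheme of finite type over $\Z$ \cite{Sil98}. Fix generators $\Phi_i(F)/(\Res F)^{e_i}$ of its coordinate ring, where $\Phi_i$ is an integral form of degree $2de_i$. Let $h_{\mathrm{mod}}(f)$ be the Weil height of the point of affine space formed by their values at $f$. Over a function field, $f$ is isotrivial exactly when $h_{\mathrm{mod}}(f)=0$. The following comparison is also in \cite[Section 2]{Yap}.

\begin{lem}\label{Moduli}
We have $h_{\mathrm{mod}}(f)\leq C\cdot H(f)$, where $C$ is effectively computable from the chosen generators. Moreover, $H(f)>0$.
\end{lem}

\begin{proof}
Evaluate the generators at a normalized lift $F$ of any conjugate of $f$ over $\C_v$. If $L_i$ is the sum of the absolute values of the coefficients of $\Phi_i$, then
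\[
\log^+|\Phi_i(F)|_v\leq\ep_v\log L_i+2de_i\log^+|F|_v\leq C\rho_F.
\]
Take the maximum over $i$ and the infimum over $F$, and sum over $v$. Positivity follows from this for function fields, and from $\sum_vn_v\ep_v=1$ for number fields.
\end{proof}

\section{Separation and Labelling of Points}\label{sec:Separation}

The goal of this section is to find a coordinate in which a given finite set has two large subsets lying far apart. These subsets will be used throughout Section \ref{sec:Repulsion}.

\begin{lem}\label{Separation}
Let $A\subset\PP^1(k)$ consist of $N>50$ points. After a change of coordinate, there are disjoint subsets $A_1,A_2\subset A$, each with at least $N/50$ points, such that:
\begin{enumerate}[(i)]
\item $A_1$ lies in the disc $|z|\leq1$.
\item $\delta(x,y)\leq\tfrac65\ep$ for all $x\in A_1$ and $y\in A_2$.
\item For each $\xi\in\PP^1(k)$, there is $j\in\{1,2\}$ such that $\delta(\xi,y)\leq2\ep$ for all $y\in A_j$.
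\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\infty\notin A$. Among the closed discs which are centred at a point of $A$ and contain at least $N/50$ points of $A$, choose one of least radius. As $N/50>1$, this radius is the distance between two distinct points of $A$. After an affine change of coordinate, the disc is $|z|\leq1$. By minimality, an open disc of radius $1$ centred at a point of $A$ contains fewer than $N/50$ points of $A$.

Suppose $\ep=0$. Each residue class in $|z|\leq1$ contains fewer than $N/50$ points of $A$. Collecting classes one at a time, we obtain a union of classes containing at least $N/50$ and fewer than $N/25$ points of $A$. Let $A_1$ consist of these points, and let $A_2=A\setminus A_1$. Points of $A_1$ and $A_2$ have distinct reductions, which gives (ii). The reduction of $\xi$ cannot occur in both sets, which gives (iii).

Suppose $\ep=1$. Take a maximal subset of $A\cap\{|z|\leq2\}$ with mutual distances at least $1$. By comparing areas, it has at most $25$ elements. The open unit discs about them cover $A\cap\{|z|\leq2\}$, so this set has fewer than $N/2$ points. Let $A_1=A\cap\{|z|\leq1\}$ and $A_2=A\cap\{|z|>2\}$. The chordal distance between $x\in A_1$ and $y\in A_2$ is
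\[
\frac{|x-y|}{\sqrt{(1+|x|^2)(1+|y|^2)}}\geq\frac{|y|-1}{\sqrt{2(1+|y|^2)}}\geq\frac1{\sqrt{10}}.
\]
By the triangle inequality, any $\xi$ has distance at least $1/(2\sqrt{10})$ from one of the two sets. Since $\log\sqrt{10}<\tfrac65$ and $\log(2\sqrt{10})<2$, we obtain (ii) and (iii).
\end{proof}

\section{Explicit Inequality for the Green's Function}\label{sec:Explicit}

In this section we prove Theorem \ref{Green}. As $g$ does not depend on the coordinate, it suffices to prove it with $\rho_F$ in place of $\rho$, for a normalized lift $F$ of an arbitrary conjugate of $f$. We fix such an $F$.

\subsection{At Most $d$ Points}
The norm $\|F(x)\|$ may be very small at a given point. We first show that it cannot be so small at several points unless they are close together.

\begin{lem}\label{Sylvester}
Let $1\leq m\leq d$ and let $x_1,\dots,x_m\in k^2$ be unit vectors. Then
\[
\sum_{i=1}^m\log\|F(x_i)\|\geq\log\Delta(x_1,\dots,x_m)-2d^2\rho_F.
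\]
\end{lem}

\begin{proof}
We may assume that $\Delta(x_1,\dots,x_m)\neq0$. We claim that there are unit vectors $x_{m+1},\dots,x_{2d}$ with
\begin{equation}\label{Completion}
\log\Delta(x_1,\dots,x_{2d})\geq\log\Delta(x_1,\dots,x_m)-\ep d^2.
\end{equation}
If $\ep=0$, the residue field is infinite, so each new vector can be given a reduction different from all the previous ones. If $\ep=1$, choose the new vectors independently and uniformly on the unit sphere. For each of the fewer than $2d^2$ new pairs, $|x_i\wedge x_j|^2$ is uniformly distributed on $[0,1]$, so $\log|x_i\wedge x_j|$ has mean $-\tfrac12$. Some choice therefore satisfies \eqref{Completion}.

Let $\cB$ consist of the $2d$ forms $uP$ and $uQ$, where $u$ runs over the monomials of degree $d-1$. Its coefficient matrix is Sylvester's matrix, so $\cB$ is a basis of $V_{2d}$ with $|\det\cB|=|\Res F|=1$. The values of these forms at a unit vector $x$ make up a vector of norm at most $\|F(x)\|$. When $\ep=1$, this is because $\sum_u|u(x)|^2\leq1$. By \eqref{Vandermonde} and Hadamard's inequality, or its ultrametric counterpart,
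\[
\log\Delta(x_1,\dots,x_{2d})\leq\sum_{i=1}^{2d}\log\|F(x_i)\|.
\]
For $i>m$, we use the bound
\[
\|F(x_i)\|\leq(2d+2)^{\ep/2}|F|\leq\exp\big(\tfrac12\ep d+\log^+|F|\big).
\]
These terms contribute at most $\ep d^2+2d\log^+|F|$. Together with \eqref{Completion}, this proves the lemma.
\end{proof}

\begin{lem}\label{FewPoints}
Let $1\leq m\leq d$ and let $x_1,\dots,x_m\in\PP^1(k)$ be distinct. Then
\[
\sum_{i<j}g(x_i,x_j)\geq-6md\rho_F.
\]
\end{lem}

\begin{proof}
By homogeneity, Lemma \ref{Sylvester} with $m=1$ gives $\log\|F(z)\|\geq d\log\|z\|-2d^2\rho_F$ for all $z\neq0$. Iterating, we find that
\[
G(z)\geq\log\|z\|-\frac{2d^2\rho_F}{d-1}\geq\log\|z\|-4d\rho_F.
\]
Apply this to $z=F(x_i)$ and write $\Delta=\Delta(x_1,\dots,x_m)$. By \eqref{G-rules} and Lemma \ref{Sylvester},
\[
d\sum_iG(x_i)\geq\log\Delta-2d^2\rho_F-4md\rho_F\geq\log\Delta-6d^2\rho_F.
\]
Consequently,
\[
\sum_{i<j}g(x_i,x_j)=-\log\Delta+(m-1)\sum_iG(x_i)\geq-\Big(1-\frac{m-1}{d}\Big)\log\Delta-6(m-1)d\rho_F.
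\]
The first term on the right is non-negative because $\Delta\leq1$.
\end{proof}

\subsection{Any Number of Points}
Let
\[
\cK:=\{z\in k^2\setminus\{0\}:G(z)\leq0\},
\]
and note that $F(\cK)\subset\cK$ by \eqref{G-rules}. We convert Lemma \ref{FewPoints} into a statement about forms which are bounded on $\cK$, because such a statement can be iterated.

\begin{lem}\label{Basis}
Let $\theta>1$, and let $n=td^J$ with integers $1\leq t\leq d$ and $J\geq0$. Then $V_n$ has a basis $\cB$ whose elements are bounded by $\theta^{J+1}$ on $\cK$ and which satisfies
\[
\log|\det\cB|\geq-6(J+1)nd\rho_F.
\]
\end{lem}

\begin{proof}
Suppose first that $J=0$. Let $\Delta_t>0$ be the supremum of $\Delta(z_1,\dots,z_t)$ over $z_i\in\cK$. For non-proportional $z_i,z_j\in\cK$ we have $\log|z_i\wedge z_j|\leq-g(z_i,z_j)$. So $\log\Delta_t\leq6td\rho_F$ by Lemma \ref{FewPoints}. Choose $z_1,\dots,z_t\in\cK$ with $\Delta(z_1,\dots,z_t)\geq\Delta_t/\theta$, and let $\cB$ consist of the Lagrange forms
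\[
p_i(Z)=\prod_{j\neq i}\frac{Z\wedge z_j}{z_i\wedge z_j}\qquad(1\leq i\leq t).
\]
Replacing $z_i$ by $Z\in\cK$ multiplies $\Delta(z_1,\dots,z_t)$ by $|p_i(Z)|$, so $|p_i(Z)|\leq\theta$. By \eqref{Vandermonde}, $|\det\cB|=1/\Delta(z_1,\dots,z_t)\geq1/\Delta_t$. This settles the case $J=0$.

Now suppose that $\cB$ has been constructed for $n=td^J$. Let $\cB_0$ be the basis of $V_d$ given by the case $J=0$, $t=d$. By Lemma \ref{Tensor}, the forms $p(P,Q)\,q$ with $p\in\cB$ and $q\in\cB_0$ make up a basis $\cB'$ of $V_{nd}$, and
\[
\log|\det\cB'|=d\log|\det\cB|+n\log|\det\cB_0|\geq-6(J+2)(nd)\,d\rho_F.
\]
Since $F(\cK)\subset\cK$, these forms are bounded by $\theta^{J+2}$ on $\cK$. The lemma follows by induction on $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Green}]
Put $J=\lfloor\log N/\log d\rfloor$, $t=\lfloor N/d^J\rfloor$ and $n=td^J$. Then
\[
2\leq n\leq N<2n,\qquad n<d^{J+1},\qquad J+1\leq\ell(N).
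\]
Let $z_1,\dots,z_n\in\cK$. Apply \eqref{Vandermonde} and Hadamard's inequality to the basis in Lemma \ref{Basis}, and let $\theta\to1$. Using $\log d\leq d/2$ and $\ep\leq\rho_F$, we get
\[
\log\Delta(z_1,\dots,z_n)\leq6(J+1)nd\rho_F+\tfrac12\ep n\log n\leq\tfrac{25}4(J+1)nd\rho_F.
\]
The group $|k^\times|$ is dense in the positive reals. So every point of $\PP^1(k)$ has representatives in $\cK$ at which $G$ is arbitrarily close to $0$. It follows that the mean of $g$ over the pairs from any $n$ distinct points is at least
\[
-\frac{25(J+1)d\rho_F}{2(n-1)}\geq-\frac{50\,\ell(N)\,d\rho_F}{N},
\]
since $n-1\geq n/2\geq N/4$. Averaging over the $n$-element subsets of $\{x_1,\dots,x_N\}$ completes the proof.
\end{proof}

\section{Repulsion at a Single Place}\label{sec:Repulsion}

For a finite set $X\subset\PP^1(k)$, let $E(X)$ be the mean of $g(x,y)$ over pairs of distinct points of $X$. Theorem \ref{Green} says that $E(X)$ cannot be very negative. We now show that it cannot be small, compared with $\rho$, for all large subsets of a given set.

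\begin{prop}\label{Repulsion}
Let $M\geq2d+2$ be an integer, and let $A\subset\PP^1(k)$ be a finite set with at least $162450\,M$ points. Suppose that
\[
\eta\geq\frac{25\rho\,d\,\ell(2M)}{M},
\]
and that $E(X)\leq\eta$ for every subset $X\subset A$ with $M$ elements. Then $\rho\leq260\,\eta$.
\end{prop}

\begin{proof}
Choose the coordinate and the sets $A_1,A_2$ as in Lemma \ref{Separation}. Each of them has at least $3249M=57^2M$ points. Let $F$ be a normalized lift of $f$ in this coordinate, so that
\[
g(x,y)=\delta(x,y)+G(x)+G(y).
\]
For an $M$-element set $X$, write $G(X)$ for the mean of $G$ on $X$, and $I(X)\geq0$ for the mean of $\delta$ over pairs of distinct points of $X$. Then $E(X)=I(X)+2G(X)$, and hence
\begin{equation}\label{G-upper}
G(X)\leq\tfrac12\eta\qquad\text{if } X\subset A.
\end{equation}
For disjoint $M$-element sets $X,Y\subset\PP^1(k)$, write $g(X,Y)$ for the mean of $g$ on $X\times Y$. We have
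\[
2M(2M-1)E(X\cup Y)=M(M-1)\big(E(X)+E(Y)\big)+2M^2g(X,Y).
\]
Theorem \ref{Green} and the hypothesis on $\eta$ give $E(X\cup Y)\geq-\eta$. Therefore
\begin{equation}\label{Cross}
g(X,Y)\geq-2\eta-\frac{M-1}{2M}\big(E(X)+E(Y)\big).
\end{equation}
Note that \eqref{Cross} does not require $X$ or $Y$ to lie in $A$. We proceed in three steps.

\medskip\noindent
\emph{Step 1: The points of $A_1$ do not cluster.} Let $X\subset A_1$ and $Y\subset A_2$ have $M$ elements. By \eqref{Cross} and Lemma \ref{Separation}(ii),
\[
G(X)+G(Y)\geq g(X,Y)-\tfrac65\ep\geq-3\eta-\tfrac65\ep.
\]
Thus
\[
I(X)\leq I(X)+I(Y)=E(X)+E(Y)-2\big(G(X)+G(Y)\big)\leq8\eta+\tfrac{12}5\ep.
\]
If $\ep=1$, cover the unit disc by $57^2$ squares of side $2/57$. Each has diameter less than $e^{-3}$, and one of them contains $M$ points of $A_1$. The chordal distance is at most the Euclidean distance, so these points form a set $X$ with $I(X)\geq3$. Hence $\eta\geq3/40$. In all cases we conclude that $\ep\leq\tfrac{40}3\eta$, and so
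\begin{equation}\label{Spread}
\ep\leq14\eta,\qquad I(X)\leq40\eta\quad\text{for every $M$-element set } X\subset A_1.
\end{equation}

\medskip\noindent
\emph{Step 2: $F$ is large on most of $A_1$.} Let $X_0$ consist of $M$ points of $A_1$ at which $\|F(x)\|$ is smallest. By \eqref{Spread} and averaging, $X_0$ has a subset of $2d+2$ points on which the mean of $\delta$ is at most $40\eta$. For at least $d+1$ points $x$ of this subset, the sum of $\delta(x,y)$ over the other $2d+1$ points $y$ is at most $80(2d+1)\eta\leq200d\eta$. Since $\delta\geq0$, we obtain a set $T\subset X_0$ of $d+1$ points such that
\[
\sum_{y\in T\setminus\{x\}}\delta(x,y)\leq200d\eta\qquad\text{for all } x\in T.
\]
By Lagrange interpolation,
\[
F(Z)=\sum_{x\in T}F(x)\prod_{y\in T\setminus\{x\}}\frac{Z\wedge y}{x\wedge y}.
\]
Comparing coefficients gives
\[
|F|\leq\big((d+1)2^d\big)^{\ep}\,e^{200d\eta}\max_{x\in T}\|F(x)\|.
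\]
Here $\big((d+1)2^d\big)^\ep\leq e^{2d\ep}\leq e^{28d\eta}$. By the choice of $X_0$, it follows that
\begin{equation}\label{F-large}
\log\|F(x)\|\geq\log|F|-228d\eta\qquad\text{for all } x\in A_1\setminus X_0.
\end{equation}

\medskip\noindent
\emph{Step 3: Comparison with preimages.} Apply Lemma \ref{Separation}(iii) to $\xi=f(x)$ for each $x\in A_1\setminus X_0$. There are at least $2M$ such points $x$. So we can find $j\in\{1,2\}$ and an $M$-element set $X\subset A_1\setminus X_0$ such that
\[
\delta(f(x),y)\leq2\ep\leq14d\eta\qquad\text{for all } x\in X,\ y\in A_j.
\]
In particular, $f(X)$ does not meet $A_j$. Fix any $M$-element set $Y\subset A_j$. Representing $f(x)$ by the vector $F(x)$ in \eqref{def:g}, we see that
\[
g(f(x),y)=\delta(f(x),y)-\log\|F(x)\|+d\,G(x)+G(y).
\]
By \eqref{G-upper}, $d\,G(X)+G(Y)\leq d\eta$. Together with \eqref{F-large}, this yields
\begin{equation}\label{Forward}
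\frac1{M^2}\sum_{x\in X}\sum_{y\in Y}g(f(x),y)\leq-\log|F|+243d\eta.
\end{equation}

For each $y\in Y$, choose one of its $d$ preimages, counted with multiplicity, uniformly and independently at random. The chosen points form a set $W\subset\PP^1(k)$ which has $M$ elements and is disjoint from $X$. By Lemma \ref{Pullback}, for distinct $y,y'\in Y$,
\[
\frac1{d^2}\sum_{f(z)=y}\ \sum_{f(z')=y'}g(z,z')=\frac1d\,g(y,y').
\]
So the expected value of $E(W)$ is $E(Y)/d\leq\eta$. By Lemma \ref{Pullback} and \eqref{Forward}, the expected value of $g(X,W)$ is at most $-\frac1d\log|F|+243\eta$. Apply \eqref{Cross} to $X$ and $W$ and take expectations. We obtain
\[
-\frac1d\log|F|+243\eta\geq-3\eta.
\]
Hence $\rho\leq\rho_F=\ep+\frac1d\log^+|F|\leq14\eta+246\eta=260\eta$.
\end{proof}

\section{Extremal Examples}\label{sec:Examples}

We justify the claims of sharpness made in the introduction. The maps involved are all classical.

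\subsection*{The product $ds$}
Let $d=q$ be a prime power, and let $f(z)=z^q+tz$ be the Carlitz polynomial over $\F_q(t)$. Let $a\in\F_q[t]$ be irreducible of degree $k$, and let $K$ be generated over $\F_q(t)$ by the $q^k$ points of $a$-torsion of the Carlitz module. These points form a set stable under $f$, so they are preperiodic.

The fixed point $0$ has multiplier $t$. Hence $f$ is not isotrivial, and every place above $t=\infty$ is bad. At all other places $f$ has good reduction. By \cite[Chapter 12]{Rosen}, we therefore have $s=(q^k-1)/(q-1)$. So $f$ has more than $(d-1)s$ preperiodic points in $\PP^1(K)$, while $\ell(s)\leq k+1$.

\subsection*{Number fields}
Over $\Q$, the polynomial $z+\prod_{i=1}^d(z-i)$ has $s=1$ and $d+1$ rational fixed points. Over the $m$th cyclotomic field with $m\geq 3$, the map $z^d$ has $s=\varphi(m)/2$ and at least $m$ rational preperiodic points. If $m$ is a product of all primes up to some bound, then $m\gg s\log\log s$. Thus the factor $\ell(s)$ in Corollary \ref{PrePer} cannot be replaced by a constant.

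\subsection*{Small heights}
Let $f(z)=z+1+\prod_{i=0}^{d-1}(z-i)$ over $\Q$, so that $s=1$ and $H(f)\geq1$. As $f(z)>z$ for all integers $z\geq0$, the point $0$ is not preperiodic. We have $f^d(0)=d$, and $f(z)+1\leq(z+1)^d$ for $z\geq d$. Hence
\[
\hh_f(0)=d^{-d}\,\hh_f(d)\leq d^{-d}\log(d+1).
\]
For $s=1$, Corollary \ref{Lang} is therefore optimal apart from the constant in the exponent.

\subsection*{The Green's function}
Let $v$ be non-archimedean and let $0<|\pi|<1$. Let $a_1=0,a_2,\dots,a_d$ be integral elements with distinct reductions, and let $f(z)=\pi^{-1}\prod_i(z-a_i)$. The lift $F=\big(\prod_i(X-a_iY),\ \pi Y^d\big)$ has $|F|=1$ and $|\Res F|=|\pi|^d$, so $\rho\leq\frac1{2d}\log|\pi|^{-1}$.

Since $F(a_i,1)=\pi\cdot(0,1)$, \eqref{G-rules} gives $G(a_i,1)=\frac1{d-1}\log|\pi|$. Thus
\[
g(a_i,a_j)=\frac{\log|\pi|}{d-1}\leq-2\rho\qquad\text{for } i\neq j.
\]
For $N=d$, Theorem \ref{Green} gives the lower bound $-100\rho$. So $\rho>0$, and the factor $d$ in that theorem cannot be replaced by $o(d)$.

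\section{Counting Small Points}\label{sec:Count}

\begin{proof}[Proof of Theorem \ref{Main}]
Write $H=H(f)$ and $\rho_v=\rho_v(f)$. By Lemma \ref{Moduli}, $H>0$. At most $s$ places contribute to $H$, so there is a place $w$ with
\begin{equation}\label{Worst}
n_w\rho_w\geq H/s>0.
\end{equation}
Put $M=\lceil10^6\,ds\,\ell(s)\rceil$. Since $2M\leq2^{22}ds\,\ell(s)$ and $\ell(s)\geq1$, we have
\[
\ell(2M)\leq23+\ell(s)+\log_2\ell(s)\leq25\,\ell(s).
\]
Therefore
\begin{equation}\label{ChoiceM}
\frac{50\,d\,\ell(2M)}{M}\leq\frac1{800\,s}.
\end{equation}

Suppose, for a contradiction, that there is a set $A\subset\PP^1(K)$ of $162450\,M$ points, each of canonical height at most $H/(1000s)$. Let $X\subset A$ have $M$ elements, and let $E_v(X)$ be the mean of $g_v$ over pairs of distinct points of $X$. By \eqref{Global},
\[
\sum_vn_vE_v(X)\leq\frac{H}{500\,s}.
\]
By Theorem \ref{Green} and \eqref{ChoiceM}, $E_v(X)\geq-\rho_v/(800s)$ at every place. Using this for all $v\neq w$ and then applying \eqref{Worst}, we obtain
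\[
E_w(X)\leq\frac{H}{n_ws}\Big(\frac1{500}+\frac1{800}\Big)\leq\frac{13}{4000}\rho_w.
\]
By \eqref{ChoiceM}, Proposition \ref{Repulsion} applies at $w$ with $\eta=\frac{13}{4000}\rho_w$. It gives $\rho_w\leq0.845\,\rho_w$, which is absurd.

The number of points counted in the theorem is thus less than $162450\,M$, and this is at most $2\cdot10^{11}\,ds\,\ell(s)$.
\end{proof}

\begin{rem*}
The number $s$ entered only through \eqref{Worst}. So in Theorem \ref{Main} and its corollaries it may be replaced by the ratio $H(f)/\max_vn_v\rho_v(f)$, which lies between $1$ and $s$.
\end{rem*}

\begin{proof}[Proof of Corollaries \ref{PrePer} and \ref{Lang}]
Preperiodic points have canonical height $0$, so Corollary \ref{PrePer} is immediate.

Now let $x$ be non-preperiodic, and put $B=\lfloor2\cdot10^{11}\,ds\,\ell(s)\rfloor$. The $B+1$ points $x,f(x),\dots,f^B(x)$ are distinct and have heights at most $d^B\hh_f(x)$. By Theorem \ref{Main}, it follows that $d^B\hh_f(x)>H(f)/(1000s)$. Since $d^B\leq(ds)^{2\cdot10^{11}ds}$ and $1000s\leq(ds)^{11}$, Corollary \ref{Lang} follows.
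\end{proof}

\end{document}
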